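\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}
\title{Jacobi groups, Euler classes, and Bott's vanishing theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The primary classes of a transversely oriented foliation of even codimension $q$ are the polynomials in the Euler and Pontryagin classes of its normal bundle. Bott's theorem kills the rational Pontryagin ring above degree $2q$, but it leaves room for multiples of the Euler class up to degree $3q$. We show that, for every even $q\geq 6$, primary classes do survive above degree $2q$, and in fact up to degree $3q-4$. Between the degrees $2q$ and $3q-2\sqrt q\log q$, the number of independent classes is asymptotic to the upper bound given by Bott's theorem. The examples are real-analytic and arise from actions of the rational Jacobi group. Finally, we obtain flat bundles with closed $q$-dimensional fibres that have nonzero Miller--Morita--Mumford classes in degrees up to $2q-4$.
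\end{abstract}

\section{Introduction}

The first topological obstruction to integrability was found by Bott \cite{bott}, who showed that the rational Pontryagin ring of the normal bundle of a codimension $q$ foliation vanishes above degree $2q$. His theorem is a statement about the map
\begin{equation}\label{eqn:nu}
\nu^*: H^\bullet(B\SO(q);\Q)\longrightarrow H^\bullet(B\Gamma_q^+;\Q),
\end{equation}
where $B\Gamma_q^+$ is Haefliger's \cite{haefliger} classifying space for transversely oriented smooth foliations.

When $q=2n$ is even, the source of (\ref{eqn:nu}) is $P\oplus eP$, where $P=\Q[p_1,\dots,p_n]$ and $e$ is the Euler class. Bott's argument does not apply to $e$, which cannot be computed from the curvature of an arbitrary linear connection \cite{milnor}. It shows only that $eP$ vanishes above degree $3q$. This raises the question of whether any class survives between the degrees $2q$ and $3q$, and if so, how many. The closest earlier results are the following.
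\begin{itemize}
\item By a theorem of Thurston \cite{thurston:groups}, the map (\ref{eqn:nu}) is injective in degrees at most $q+2$. In particular, $e^2\neq0$ when $q=2$. Taking products, one finds that $e^2$, which has degree $2q$, is nonzero in every even codimension.
\item When $q=2$, the only class in question is $e^3$ \cite[Problem 15.4]{hurder:problems}. Nariman \cite{nariman:surface} showed that its nonvanishing is equivalent to a problem of Kotschick and Morita \cite{km}, namely the nonvanishing of the class $\kappa_2$ for flat surface bundles.
\item Nariman \cite{nariman:vanest} has recently proved that $\kappa_2$ is nonzero in the \emph{continuous} cohomology of the diffeomorphism group of a surface of large genus. This does not produce a foliation.
\end{itemize}
We do not know of a published example, in any codimension, of a nonzero rational primary class of degree greater than $2q$. A recent survey of the subject is \cite{hurder:survey}.

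The main objective of this paper is to construct such examples in large numbers. Our result (Theorem \ref{thm:main}) is the following.
\begin{quote}
\emph{Let $q=2n$ and $0\leq m<n$. If $\varphi\in P$ has degree $4m$ and does not lie in the ideal $(p_{n-m+1},\dots,p_n)$, then $e\varphi$ is nonzero for some real-analytic foliation of codimension $q$.}
\end{quote}
For instance, $ep_1^{n-1}$ is nonzero in degree $3q-4$. Thus classes survive above degree $2q$ for every even $q\geq6$. Moreover, in the degrees $d$ with $2q<d\leq 3q-2\sqrt q\log q$, the theorem accounts for a proportion tending to $1$ of the classes that Bott's theorem allows (Corollary \ref{cor:count}).

This falls short of a full description of the kernel of (\ref{eqn:nu}). We say nothing about the polynomials in the excluded ideal. In particular, we do not reach the top degree $3q$, and we obtain no class above degree $2q$ when $q$ is $2$ or $4$.

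Our key observation is that the same two transverse dimensions can be used twice. A flat plane bundle can have a nonzero Euler class $\varepsilon$, as Milnor \cite{milnor} discovered. On the other hand, a plane can serve as the parameter space for a family of flat line bundles whose Chern class $u$ satisfies $u^2\neq 0$. The standard example is the Poincar\'e bundle, which was used as such a family by Lusztig \cite{lusztig}. The two structures are combined in the Jacobi group. Over $\Z$ the Euler class is lost \cite{sullivan}, but over $\Q$ we find that $\varepsilon u^2\neq0$. A sphere bundle then converts the powers of $u$ into Pontryagin classes of the normal bundle without killing its Euler class.

The paper is organized as follows. In \S\ref{sec:haefliger}, we recall how group actions give rise to Haefliger structures. In \S\ref{sec:jacobi}, we introduce the rational Jacobi group and prove that $\varepsilon u^2\neq0$. The main theorem is proved in \S\ref{sec:main}, and it is applied to flat bundles in \S\ref{sec:flat}.

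Throughout, homology and cohomology have rational coefficients unless otherwise stated. A cohomology class is then nonzero if and only if it pairs nontrivially with some homology class. The cohomology of a group always means that of the underlying discrete group.

\section{Haefliger structures and group actions}\label{sec:haefliger}

In this section, we fix notation and reduce the problem to one in equivariant cohomology. All of the material here is standard.

\subsection{Primary classes}

Let $\Gamma_q^+$ be the \'etale groupoid of germs of orientation-preserving smooth diffeomorphisms of $\R^q$. A $\Gamma_q^+$-structure on a space is a \v Cech cocycle with values in $\Gamma^+_q$, up to equivalence. The derivatives of its transition germs define an oriented vector bundle, the \emph{normal bundle}. The universal normal bundle is classified by a map $\nu:B\Gamma_q^+\to B\SO(q)$.

From now on, $q=2n$. We write $P^{d}$ for the part of $P=\Q[p_1,\dots,p_n]$ of cohomological degree $d$. Recall that
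\[
H^\bullet(B\SO(q))=P\oplus eP,\qquad e^2=p_n.
\]

\begin{thm}[\cite{bott}]\label{thm:bott}
If $d>2q$, then $\nu^*(P^d)=0$.
\end{thm}

\begin{rmk}\label{rmk:upper}
It follows that, above degree $2q$, the image of $\nu^*$ is spanned by the images of the spaces $eP^{4m}$ with $n/2<m\leq n$. For $m\leq n$, the dimension of $P^{4m}$ is the number $\mathsf p(m)$ of partitions of $m$.
\end{rmk}

\subsection{Homotopy quotients}

\begin{dfn}
Let $G$ be a discrete group acting on a space $X$. The \emph{homotopy quotient} is $X_G=EG\times_G X$.
\end{dfn}

\begin{lemma}\label{lemma:action}
Suppose that $G$ acts on an oriented $q$-manifold $X$ by orientation-preserving diffeomorphisms. Then $X_G$ has a $\Gamma_q^+$-structure whose normal bundle is $(TX)_G$.
\end{lemma}

\begin{proof}
The bundle $X_G\to BG$ has local trivializations $U\times X$ whose transition functions are locally constant maps to $G$. Compose the projections $U\times X\to X$ with oriented charts of $X$. The resulting maps to $\R^q$ differ on overlaps by local diffeomorphisms, whose germs form a cocycle. Their derivatives are the transition functions of $(TX)_G$.
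\end{proof}

Therefore, to prove that $\nu^*c\neq0$ for a given $c\in H^\bullet(B\SO(q))$, it is enough to find an action for which $c\bigl((TX)_G\bigr)\neq0$.

\begin{rmk}\label{rmk:suspension}
If $Y$ is a connected manifold with a map to $BG$, then the pullback of $X_G$ to $Y$ is the manifold $\widetilde Y\times_{\pi_1Y}X$. On this manifold, the structure of Lemma \ref{lemma:action} is an actual foliation, whose leaves are the images of the sets $\widetilde Y\times\{x\}$. If the action is real-analytic, then so is the foliation, for any analytic structure on $Y$. An invariant volume form on $X$ gives a transverse invariant volume form.
\end{rmk}

\section{The rational Jacobi group}\label{sec:jacobi}

In this section, we describe a group $J$ that acts on the plane and on a circle bundle over the plane. The action determines two classes $\varepsilon,u\in H^2(J)$, and the goal is to show that $\varepsilon u^2\neq0$.

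\subsection{Definitions}

\begin{dfn}
The \emph{rational Jacobi group} $J$ is the group of transformations of $\R^2\times\R/\Z$ of the form
\begin{equation}\label{eqn:jacobi}
(x,s)\longmapsto (Ax+a,\; s+b\cdot x+c),
\end{equation}
where $A\in\SL_2(\Q)$, $a,b\in\Q^2$, and $c\in\Q/\Z$.
\end{dfn}

In terms of the parameters, the group law is
\begin{equation}\label{eqn:law}
(A,a,b,c)(A',a',b',c')=(AA',\;Aa'+a,\;b'+A'^{\,T}b,\;c+c'+b\cdot a').
\end{equation}
Let $N\subset J$ be the subgroup defined by $A=1$. There are exact sequences
\begin{gather}
1\to N\to J\to\SL_2(\Q)\to1,\label{eqn:seq1}\\
0\to\Q/\Z\to N\to\Q^4\to0.\label{eqn:seq2}
\end{gather}

The action (\ref{eqn:jacobi}) commutes with the translations of $\R/\Z$ and covers an affine action on $\R^2$. Let $B=(\R^2)_J$. Since $\R^2$ is contractible, the projection $B\to BJ$ is a homotopy equivalence, and we use it to identify $H^\bullet(B)$ with $H^\bullet(J)$.

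\begin{dfn}
The class $\varepsilon\in H^2(J)$ is the Euler class of the plane bundle $E=(T\R^2)_J$ over $B$. The class $u\in H^2(J)$ is the first Chern class of the principal circle bundle $(\R^2\times\R/\Z)_J$ over $B$.
\end{dfn}

\begin{rmk}\label{rmk:flat}
The derivative of $x\mapsto Ax+a$ is the constant matrix $A$, so $E$ is the pullback of the tautological flat bundle over $B\SL_2(\Q)$. By Chern--Weil theory, the rational Pontryagin classes of a flat bundle vanish \cite[Appendix C]{ms}. Thus $p(E)=1$.
\end{rmk}

\subsection{The Euler class}

Let $\varepsilon_0\in H^2(\SL_2(\Q))$ be the Euler class of the tautological flat bundle. The following fact is well known, and we include a proof.

\begin{lemma}\label{lemma:euler}
$\varepsilon_0\neq0$.
\end{lemma}

\begin{proof}
Let $S$ be the preimage of $\SL_2(\Q)$ in the universal covering group of $\SL_2(\R)$. Up to sign, the integral Euler class is the class of the central extension $0\to\Z\to S\to\SL_2(\Q)\to1$ (see \cite{milnor}). If $\varepsilon_0=0$, then the inclusion $\Z\to\Q$ extends to a homomorphism $\psi:S\to\Q$.

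Let $v_+(r)$ and $v_-(r)$ be the one-parameter subgroups of the universal cover that lift
\[
\begin{pmatrix}1&r\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\r&1\end{pmatrix},
\]
respectively, and let $h\in S$ be a lift of $\mathrm{diag}(2,1/2)$. A one-parameter subgroup has a unique lift, so
\[
h^{\pm1}v_\pm(r)h^{\mp1}=v_\pm(4r)=v_\pm(r)^4.
\]
Hence $\psi(v_\pm(r))=0$ for all $r\in\Q$, and $\psi$ vanishes on $w=v_+(1)v_-(-1)v_+(1)$.

On the other hand, $w$ lifts a rotation of order $4$. The preimage of $\SO(2)$ is isomorphic to $\R$, so $w$ has infinite order. Thus $w^4$ is a nonzero element of $\Z$ with $\psi(w^4)=0$, which is a contradiction.
\end{proof}

\subsection{The Poincar\'e bundle}

\begin{lemma}\label{lemma:fibre}
$H^r(N)=0$ for $r>4$. The space $H^4(N)$ is one-dimensional, and $\SL_2(\Q)$ acts trivially on it.
\end{lemma}

\begin{proof}
The group $\Q/\Z$ is an increasing union of finite groups, so it has no rational homology in positive degrees. By (\ref{eqn:seq2}), $H_\bullet(N)=H_\bullet(\Q^4)$. Writing $\Q^4$ as the union of the lattices $\frac1{k!}\Z^4$, we see that $H_\bullet(\Q^4)=\bigwedge^\bullet\Q^4$. This gives the dimensions. The action on $H^4(N)$ is trivial because $\SL_2(\Q)$ is perfect.
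\end{proof}

\begin{lemma}\label{lemma:poincare}
The restriction of $u^2$ to $N$ is nonzero.
\end{lemma}

\begin{proof}
By (\ref{eqn:law}), the elements $(1,a,b,0)$ with $a,b\in\Z^2$ form a subgroup $\Lambda\cong\Z^4$ of $N$. It is enough to show that $u^2$ is nonzero on $(\R^2)_\Lambda$.

We may take $E\Lambda=\R^2\times\R^2$, with coordinates $(x',y)$, where $(a,b)$ acts by translation. The equation $x'=x$ defines a torus $T^4\subset E\Lambda\times_\Lambda\R^2$. Over this torus, the circle bundle is the quotient of $\R^2\times\R^2\times\R/\Z$ by the transformations
\[
(x,y,s)\longmapsto(x+a,\;y+b,\;s+b\cdot x).
\]
The form $ds-y\cdot dx$ is invariant under these transformations, so it defines a connection. Its curvature is $dx_1\wedge dy_1+dx_2\wedge dy_2$, which represents $u$ up to sign. Therefore $\int_{T^4}u^2=\pm2$.
\end{proof}

The results of this section may be combined as follows.

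\begin{prop}\label{prop:key}
The class $\varepsilon u^2\in H^6(J)$ is nonzero.
\end{prop}

\begin{proof}
Consider the Hochschild--Serre spectral sequence of (\ref{eqn:seq1}),
\[
E_2^{k,r}=H^k\bigl(\SL_2(\Q);H^r(N)\bigr)\Longrightarrow H^{k+r}(J).
\]
By Remark \ref{rmk:flat}, $\varepsilon$ is represented by $\varepsilon_0\in E_2^{2,0}$. The class $u^2$ is represented by $u^2|_N\in E_2^{0,4}$. Since the spectral sequence is multiplicative, $\varepsilon u^2$ has filtration at least $2$ and is represented by
\[
\varepsilon_0\otimes u^2|_N\in E_2^{2,4}=H^2(\SL_2(\Q))\otimes H^4(N).
\]
This element is nonzero by Lemmas \ref{lemma:euler} and \ref{lemma:poincare}. A differential with target $E^{2,4}$ has its source in a row $r>4$, and those rows vanish by Lemma \ref{lemma:fibre}. So the element remains nonzero in $E_\infty^{2,4}$.
\end{proof}

\begin{rmk}
It is essential to allow denominators. Sullivan \cite{sullivan} proved that the rational Euler class of a flat $\SL_k(\Z)$-bundle vanishes, so Proposition \ref{prop:key} is false for the integral Jacobi group. The group $\SL_2(\Q)$ preserves no lattice in the plane, but it does normalize $N$, and $N$ has the rational cohomology of a torus.
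\end{rmk}

\section{Primary classes above degree $2q$}\label{sec:main}

In this section, we use $m$ copies of $J$ to act on $\R^{2m}\times S^{2\ell}$, where $m+\ell=n$. We compute the characteristic classes of these actions, deduce the main theorem, and compare the result with Bott's upper bound.

\subsection{Products}

Fix $m\geq0$, and let $G=J^m$ act factorwise on $\R^{2m}=(\R^2)^m$. Taking $EG=(EJ)^m$, we have $(\R^{2m})_G=B^m$. Denote by $E_i$, $\varepsilon_i$, and $u_i$ the pullbacks of $E$, $\varepsilon$, and $u$ from the $i$th factor.

For $g=(A_i,a_i,b_i,c_i)_{i=1}^m\in G$ and $x=(x_i)_{i=1}^m\in(\R^2)^m$, let
\[
\tau(g,x)=\sum_{i=1}^m(b_i\cdot x_i+c_i)\in\R/\Z.
\]
By (\ref{eqn:law}), $\tau$ satisfies the cocycle identity $\tau(gg',x)=\tau(g,g'x)+\tau(g',x)$. Thus $G$ acts on $\R^{2m}\times\C$ by
\[
g(x,z)=\bigl(gx,\;\exp(2\pi\sqrt{-1}\,\tau(g,x))\,z\bigr).
\]
The homotopy quotient is a Hermitian line bundle $L\to B^m$. It is the tensor product of the line bundles coming from the factors, so
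\[
c_1(L)=u_1+\dots+u_m.
\]

\begin{lemma}\label{lemma:product}
The class $\varepsilon_1\cdots\varepsilon_m\,c_1(L)^{2m}\in H^{6m}(B^m)$ is nonzero.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:key}, there is a class $\zeta\in H_6(B)$ with $\langle\varepsilon u^2,\zeta\rangle=1$. Expand $(u_1+\dots+u_m)^{2m}$ and pair with $\zeta\times\dots\times\zeta$. The only term that contributes is the one of degree $6$ in every factor, so
\[
\bigl\langle\varepsilon_1\cdots\varepsilon_m\,c_1(L)^{2m},\;\zeta\times\dots\times\zeta\bigr\rangle=\frac{(2m)!}{2^m}.\qedhere
\]
\end{proof}

\subsection{Sphere bundles}

Suppose that $m<n$, and let $\ell=n-m$. We view $S^{2\ell}$ as the unit sphere in $\C^\ell\oplus\R$.

\begin{dfn}
Let $t=(t_1,\dots,t_\ell)\in\Z^\ell$. For $s\in\R/\Z$, let $R_t(s)$ be the rotation of $S^{2\ell}$ that multiplies the $j$th complex coordinate by $\exp(2\pi\sqrt{-1}\,t_js)$. The $G$-manifold $X_t$ is $\R^{2m}\times S^{2\ell}$, equipped with the action
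\[
g(x,y)=\bigl(gx,\;R_t(\tau(g,x))\,y\bigr).
\]
\end{dfn}

\begin{rmk}\label{rmk:analytic}
The manifold $X_t$ has dimension $q$, and the action is real-analytic. The derivative of $g$ is block triangular, with diagonal blocks $A_1,\dots,A_m$ and the derivative of a rotation. Hence the action preserves the product volume form.
\end{rmk}

For $\varphi\in P$, define a polynomial in $t$ by
\[
\widehat\varphi(t)=\varphi(\sigma_1,\dots,\sigma_\ell,0,\dots,0),
\]
where $\sigma_i$ is the $i$th elementary symmetric function of $t_1^2,\dots,t_\ell^2$. Let $\nu_t=(TX_t)_G$, let $\pi:(X_t)_G\to B^m$ be the projection, and let $\pi_!$ denote integration over its fibre $S^{2\ell}$.

\begin{prop}\label{prop:formula}
For every $\varphi\in P^{4m}$,
\begin{equation}\label{eqn:formula}
\pi_!\bigl(e(\nu_t)\,\varphi(\nu_t)\bigr)=2\,\widehat\varphi(t)\;\varepsilon_1\cdots\varepsilon_m\,c_1(L)^{2m}.
\end{equation}
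\end{prop}

\begin{proof}
By construction, $\pi$ is the unit sphere bundle of $V=L^{t_1}\oplus\dots\oplus L^{t_\ell}\oplus\R$. Its vertical tangent bundle $T_\pi$ therefore satisfies $T_\pi\oplus\R\cong\pi^*V$.

The projection $X_t\to\R^{2m}$ is equivariant, so its derivative gives an exact sequence
\[
0\to T_\pi\to\nu_t\to\pi^*(E_1\oplus\dots\oplus E_m)\to0
\]
of oriented vector bundles over $(X_t)_G$. By the Whitney formulas and Remark \ref{rmk:flat},
\begin{align*}
e(\nu_t)&=e(T_\pi)\cdot\pi^*(\varepsilon_1\cdots\varepsilon_m),\\
p(\nu_t)&=\pi^*p(V)=\pi^*\prod_{j=1}^\ell\bigl(1+t_j^2\,c_1(L)^2\bigr).
\end{align*}
Thus $p_i(\nu_t)=\sigma_i\,\pi^*c_1(L)^{2i}$ for $i\leq\ell$, and $p_i(\nu_t)=0$ for $i>\ell$. Since $\varphi$ is homogeneous of degree $4m$, it follows that $\varphi(\nu_t)=\widehat\varphi(t)\,\pi^*c_1(L)^{2m}$. Finally, $\pi_!$ is linear over $H^\bullet(B^m)$, and $\pi_!\,e(T_\pi)=\chi(S^{2\ell})=2$.
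\end{proof}

\subsection{The main theorem}

To obtain examples on closed manifolds, we will use Thurston's existence theorem.

\begin{thm}[\cite{thurston:existence}]\label{thm:thurston}
Let $q\geq2$. A $\Gamma_q^+$-structure on a closed manifold $M$ whose normal bundle embeds in $TM$ is homotopic to a smooth foliation.
\end{thm}

\begin{thm}\label{thm:main}
Let $q=2n$ and $0\leq m<n$. Let $\varphi\in P^{4m}$ be a polynomial that does not lie in the ideal $(p_{n-m+1},\dots,p_n)$. Then
\begin{enumerate}
\item $\nu^*(e\varphi)$ is nonzero in $H^{q+4m}(B\Gamma_q^+)$,
\item $e\varphi$ is nonzero for a real-analytic codimension $q$ foliation, with a transverse invariant volume form, of a possibly noncompact manifold, and
\item $e\varphi$ is nonzero for a smooth codimension $q$ foliation of a closed manifold.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\ell=n-m$. The polynomials $\sigma_1,\dots,\sigma_\ell$ are algebraically independent, so the hypothesis says that $\widehat\varphi$ is not the zero polynomial. Choose $t\in\Z^\ell$ with $\widehat\varphi(t)\neq0$. By Proposition \ref{prop:formula} and Lemma \ref{lemma:product}, $e(\nu_t)\varphi(\nu_t)\neq0$. The first statement now follows from Lemma \ref{lemma:action}.

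By a theorem of Thom \cite{thom}, rational homology is spanned by the classes of closed oriented manifolds. So there is a closed connected oriented $6m$-manifold $Y$, with a map $Y\to BG\simeq B^m$, on which the right side of (\ref{eqn:formula}) is nonzero. Consider the suspension $M'=\widetilde Y\times_{\pi_1Y}X_t$. It is an $S^{2\ell}$-bundle over the total space of an affine bundle over $Y$. Choose a smooth section of the affine bundle, and let $Z\subset M'$ be the closed manifold lying over it. Integration over the fibre commutes with pullback, so $e\varphi$ is nonzero on $Z$, and hence on $M'$. In view of Remarks \ref{rmk:suspension} and \ref{rmk:analytic}, this proves the second statement.

The foliation of $M'$ induces a $\Gamma_q^+$-structure on $Z$. Let $\xi$ be its normal bundle, and let $M=S(\xi\oplus\R)\times S^1$, with projection $f:M\to Z$. The vertical tangent bundle of $f$ is isomorphic to $f^*\xi\oplus\R$, so $f^*\xi$ embeds in $TM$. By Theorem \ref{thm:thurston}, $M$ has a smooth foliation with normal bundle $f^*\xi$. Since $f$ has a section, $f^*$ is injective on cohomology. This proves the third statement.
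\end{proof}

\begin{cor}\label{cor:independent}
For $0\leq m<n$, let $\Phi_m$ be the set of monomials of degree $4m$ in $p_1,\dots,p_{n-m}$. The classes $\nu^*(e\varphi)$, where $\varphi\in\Phi_m$, are linearly independent. In particular, $\nu^*$ is injective on $eP$ in degrees at most $2q$.
\end{cor}

\begin{proof}
No nonzero linear combination of elements of $\Phi_m$ lies in the excluded ideal. If $q+4m\leq2q$, then $m\leq n-m$, and $\Phi_m$ is a basis of $P^{4m}$.
\end{proof}

\begin{cor}
For every even $q\geq6$, the highest degree in which $\nu^*$ is nonzero is either $3q-4$ or $3q$. In particular, it is greater than $2q$.
\end{cor}

\begin{proof}
The monomial $p_1^{n-1}$ belongs to $\Phi_{n-1}$, and $ep_1^{n-1}$ has degree $3q-4>2q$. By Remark \ref{rmk:upper}, the only higher degree in which $\nu^*$ can be nonzero is $3q$.
\end{proof}

\begin{ex}
The first case is $q=6$. Here $J\times J$ acts on $\R^4\times S^2$, and the class $ep_1^2$ is nonzero in degree $14$, whereas the Pontryagin ring vanishes above degree $12$. When $q=10$, the classes $ep_1^3$ and $ep_1p_2$ are independent in degree $22$, and $ep_1^4$ is nonzero in degree $26$.
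\end{ex}

\subsection{Comparison with Bott's bound}

Let $r(q,m)$ be the rank of $\nu^*$ in degree $q+4m$, and let $\mathsf p(m,\ell)$ be the number of partitions of $m$ into parts of size at most $\ell$. For $n/2<m<n$, Remark \ref{rmk:upper} and Corollary \ref{cor:independent} give
\begin{equation}\label{eqn:bounds}
\mathsf p(m,n-m)\leq r(q,m)\leq\mathsf p(m).
\end{equation}

\begin{cor}\label{cor:count}
As $q\to\infty$ through even values, $r(q,m)/\mathsf p(m)\to1$, uniformly over all $m$ such that
\[
2q<q+4m\leq3q-2\sqrt q\log q.
\]
\end{cor}

\begin{proof}
A theorem of Erd\H os and Lehner \cite{el} implies that, for any constant $C>\sqrt6/(2\pi)$, the proportion of partitions of $m$ whose largest part is at most $C\sqrt m\log m$ tends to $1$ as $m\to\infty$. We take $C=1/2$. The hypotheses give $m>q/4$ and
\[
n-m=\tfrac14\bigl(3q-(q+4m)\bigr)\geq\tfrac12\sqrt q\log q\geq\tfrac12\sqrt m\log m.
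\]
The result follows from (\ref{eqn:bounds}).
\end{proof}

\begin{rmk}
The restriction on $\varphi$ in Theorem \ref{thm:main} cannot be removed by replacing $S^{2\ell}$ with another $2\ell$-manifold with a circle action. The normal bundle would still be the sum of a flat bundle and a bundle of rank $2\ell$, so $p_i$ would still vanish for $i>\ell$. The remaining classes require a different construction.
\end{rmk}

\section{Flat bundles}\label{sec:flat}

The manifolds $X_t$ are not compact when $m>0$, so their suspensions do not directly give characteristic classes of flat bundles. In this section, we use two known theorems to pass to closed fibres. This passage follows the method of Nariman \cite{nariman:flat} \cite{nariman:surface}, and the new ingredient is Corollary \ref{cor:independent}. We assume that $q=2n\geq6$.

\subsection{Moduli spaces}

\begin{dfn}
Let $W$ be a closed oriented $q$-manifold, and let $c\in H^d(B\SO(q))$. The \emph{Miller--Morita--Mumford class} $\kappa_c$ of an oriented $W$-bundle is the class of degree $d-q$ on the base that is obtained by evaluating $c$ on the vertical tangent bundle and integrating over the fibre.
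\end{dfn}

We will consider these classes on $B\Diff_+(W)^\delta$, the classifying space for flat oriented $W$-bundles. For a flat bundle, the vertical tangent bundle is the normal bundle of a foliation. Hence, as Morita \cite{morita} observed in the case of surfaces, Theorem \ref{thm:bott} forces $\kappa_c$ to vanish when its degree exceeds $2q$. If $c\in P$, then $\kappa_c$ vanishes as soon as its degree exceeds $q$.

The fibres that we use are the following. Choose a finite simply connected $n$-dimensional complex $K$ with an $n$-connected map $K\to B\SO$. Let $U$ be a $(2n+1)$-dimensional thickening of $K$, with handles of index at most $n$, whose stable tangent bundle is classified by this map \cite{wall}. Set
\[
W_g=\partial U\mathbin{\#}g(S^n\times S^n).
\]
Then $W_g$ bounds the manifold obtained from $U$ by adding $g$ trivial $n$-handles, and the inclusion of the boundary is $n$-connected. Thus $W_g$ is simply connected, and its Gauss map $W_g\to B\SO(q)$ is $n$-connected.

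Replace $\nu:B\Gamma_q^+\to B\SO(q)$ by a fibration. Let $\mathcal M^\nu(W)$ be the space that classifies oriented $W$-bundles together with a lift along $\nu$ of the vertical tangent bundle. Let $MT\nu$ be the Thom spectrum of the negative of the universal normal bundle.

\begin{thm}[Mather, Thurston; see \cite{thurston:groups}, \cite{nariman:flat}]\label{thm:mt}
The fibre of $\nu$ is $(q+1)$-connected. For every closed connected oriented $q$-manifold $W$, the natural map $B\Diff_+(W)^\delta\to\mathcal M^\nu(W)$ induces an isomorphism on homology.
\end{thm}

In particular, $\mathcal M^\nu(W_g)$ is connected, $B\Gamma_q^+$ is simply connected, $H_n(B\Gamma_q^+;\Z)$ is finitely generated, and every lift $W_g\to B\Gamma_q^+$ of the Gauss map is $n$-connected. Under these conditions, the theorem of Galatius and Randal-Williams takes the following form.

\begin{thm}[{\cite[\S\S3--4]{grw}}]\label{thm:grw}
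The Pontryagin--Thom map from $\mathcal M^\nu(W_g)$ to the corresponding path component of $\Omega^\infty MT\nu$ induces an isomorphism on homology in a range of degrees that tends to infinity with $g$.
\end{thm}

\subsection{Algebraic independence}

\begin{thm}
Let $q=2n\geq6$, and let $D$ be a positive integer. For all sufficiently large $g$, the classes
\[
\kappa_{e\varphi}\in H^{4m}\bigl(B\Diff_+(W_g)^\delta\bigr),\qquad 1\leq m<n,\quad\varphi\in\Phi_m,
\]
satisfy no nontrivial polynomial relation of cohomological degree at most $D$.
\end{thm}

\begin{proof}
By the Thom isomorphism, a class $c\in H^{q+k}(B\Gamma_q^+)$ determines a class in $H^k(MT\nu)$, and hence an infinite loop map $\Omega^\infty MT\nu\to K(\Q,k)$. Under the maps of Theorems \ref{thm:mt} and \ref{thm:grw}, the resulting cohomology class pulls back to $\kappa_c$. For $k>0$, it is preserved by translation between the path components of $\Omega^\infty MT\nu$. It is therefore enough to show that the map
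\[
F:\Omega^\infty_0MT\nu\longrightarrow\prod_{m=1}^{n-1}\ \prod_{\varphi\in\Phi_m}K(\Q,4m)
\]
defined by the classes $\nu^*(e\varphi)$ is injective on cohomology.

For $k>0$, we have $\pi_k(\Omega_0^\infty MT\nu)\otimes\Q=H_{q+k}(B\Gamma_q^+)$, and on these groups $F$ is given by pairing with the classes $\nu^*(e\varphi)$. By Corollary \ref{cor:independent}, $F$ is surjective on rational homotopy groups. A map of rational spectra that is surjective on homotopy groups has a section up to homotopy. Thus the rationalization of $F$ has a section, and $F^*$ is injective.
\end{proof}

\begin{cor}
For every even $q\geq6$, there is a flat bundle with a closed simply connected $q$-dimensional fibre for which $\kappa_{ep_1^{n-1}}$, a class of degree $2q-4$, is nonzero.
\end{cor}

\end{document}
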